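# Skein modules of plumbed 3-manifolds, Langlands duality, and counterexamples to two Donaldson–Thomas conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjecture of Gunningham, Jordan and Safronov that the generic skein module of a closed 3-manifold is the zeroth cohomology of the Donaldson–Thomas sheaf on its representation variety. The discrepancy can be arbitrarily large, and the conjecture fails even for an integral homology sphere. We also disprove the conjectured Langlands duality for cohomological Donaldson–Thomas invariants of 3-manifolds. The skein computations follow from a closed dimension formula for all nondegenerate plumbed manifolds. For all these manifolds we prove that skein modules themselves do satisfy Langlands duality between $SL_2$ and $PGL_2$.

## 1. Introduction

### 1.1 Three conjectures

Let $\mathrm{Sk}(M)$ be the Kauffman bracket skein module of an oriented 3-manifold over $K=\mathbb C(t)$, where $t$ is the Kauffman variable. For closed $M$ it is finite-dimensional [GJS, BD, JR]. The basic question is what its dimension counts.

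Let $R(M)$ be the scheme $\mathrm{Hom}(\pi_1M,SL_2(\mathbb C))$, and let $\mathrm{Loc}_G(M)$ be the stack $\mathrm{Hom}(\pi_1M,G)/G$. Both carry a perverse sheaf of vanishing cycles $\varphi$, the Donaldson–Thomas (DT) sheaf [BBDJS, BBBJ]. The cohomology $H^*(R(M),\varphi)$ is the framed $SL_2(\mathbb C)$ Floer homology of Abouzaid and Manolescu [AM]. Write $G^\vee$ for the Langlands dual group.

**Conjecture 1** (Gunningham–Jordan–Safronov [GJS]; see the introduction of [GS]). $\mathrm{Sk}(M)\cong H^0(R(M),\varphi)\otimes K$.

**Conjecture 2** ([Kau, Conjecture 1], after Ben-Zvi, Gunningham, Jordan and Safronov). $H^*(\mathrm{Loc}_G(M),\varphi)\cong H^*(\mathrm{Loc}_{G^\vee}(M),\varphi)$ as graded vector spaces.

**Conjecture 3** (Ben-Zvi–Gunningham–Jordan–Safronov [Jor, Conjecture 1.1]). The generic $G$- and $G^\vee$-skein modules of $M$ have the same dimension.

**Previous results.** The dimension of $\mathrm{Sk}(M)$ is known for lens spaces, for $\Sigma_g\times S^1$ [GM, DW], for torus bundles [Kin], and for some other families. Belletti [Bel] gives a general upper bound.

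The main evidence for Conjecture 1 is a theorem of Detcherry, Kalfagianni and Sikora [DKS1]. If the skein module over $\mathbb Q[t^{\pm1}]$ is tame (for example, finitely generated) and the character scheme is reduced, then $\dim\mathrm{Sk}(M)$ is the number of characters. This applies to many Dehn fillings and small Seifert manifolds [DKS1, DKS2]. A local analytic counterpart of Conjecture 1 is proved in [GS].

Conjecture 2 holds for $M=T^3$ and $G=SL_p$ with $p$ prime [Kau]. Conjecture 3 has been checked in a few special families [Jor].

### 1.2 Results

Let $\Gamma$ be a finite tree with at least one edge, with vertex set $V$ and integer weights on the vertices. Let $Q$ be its adjacency matrix with the weights on the diagonal, and let $M_\Gamma$ be the plumbed 3-manifold. A *node* is a vertex of valence at least 3.

We use the following trees, where $m\ge1$.

- $\Gamma_m$ has two adjacent nodes $u,v$, of weights $-1,-2$. Two leaves of weight $-2$ are attached to $v$. Attached to $u$ are a leaf of weight $-2$ and a chain $(-3,-2,\dots,-2)$ of $m$ vertices, with the $-3$ next to $u$.
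- $\Gamma'$ is the chain $(-1,-6,-6,-1)$, with a leaf of weight $-2$ and a leaf of weight $-3$ attached to each end.

The manifold $M_m=M_{\Gamma_m}$ is a union of the $(2,2m+1)$ torus knot exterior and the twisted $I$-bundle over the Klein bottle. The manifold $M'=M_{\Gamma'}$ is a splice of two trefoils, so it is an integral homology sphere.

**Theorem A.** *Conjectures 1 and 2 are false. For every choice of orientation data for $\varphi$:*

1. $\dim\mathrm{Sk}(M_m)=10m+3$, *while* $\dim H^0(R(M_m),\varphi)=8m+3$.
2. $H^*(\mathrm{Loc}_{SL_2}(M_m),\varphi)$ *lies in odd degrees, while* $H^0(\mathrm{Loc}_{PGL_2}(M_m),\varphi)\neq0$.
3. $\dim\mathrm{Sk}(M')=19$, *while* $\dim H^0(R(M'),\varphi)\le18$.

The character scheme of $M_m$ consists of $8m+3$ reduced points. So the tameness hypothesis in [DKS1] cannot be dropped.

The skein dimensions come from a general formula. Call $\Gamma$ *nondegenerate* if deleting from $Q$ the rows and columns of any set of nodes, including the empty set, leaves a nonsingular matrix. All definite trees are nondegenerate. The resulting manifolds include every rational homology sphere that is the link of a normal surface singularity or is Seifert fibred over $S^2$.

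A *state* $(S,\varepsilon,\eta)$ consists of a set $S$ of nodes, a sign $\varepsilon_v$ for each $v\in S$, and a sign $\eta$ on each half-edge at a vertex of $S$. Put
$$c(0)=0,\qquad c(k)=\lfloor (k-1)/2\rfloor\ \ (k\ge1),\qquad c(\eta)=\prod_{v\in S}c(k_v),$$
where $k_v$ is the number of half-edges at $v$ with $\eta=-1$.

Let $C$ be a component of the topological space $\Gamma\setminus S$. It may be an open edge with no vertices. Its *ends* are the half-edges at $S$ that it contains, and $\eta_C$ is the product of their signs. Let $Q_C$ be the submatrix of $Q$ on the vertices of $C$, and put $d_C=|\det Q_C|$. Let $f_C(\varepsilon)$ be the number of solutions, with all $z_i=\pm1$ for $i\in C$, of
$$\prod_j z_j^{Q_{ij}}=1\quad(i\in C),\qquad\text{where } z_v=\varepsilon_v\text{ for }v\in S.$$
If $C$ has no vertices, then $d_C=f_C=1$. If $d_C$ is odd, then $f_C=1$.

**Theorem B.** *For every nondegenerate $\Gamma$,*
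$$\dim\mathrm{Sk}(M_\Gamma)=\sum_{(S,\varepsilon,\eta)}c(\eta)\prod_C\frac{d_C+\eta_Cf_C(\varepsilon)}2 .$$

For a Brieskorn sphere $\Sigma(a_1,a_2,a_3)$ this gives $1+\frac14\prod(a_i-1)$, the number of characters.

**Theorem C.** *For every nondegenerate $\Gamma$, the $SL_2$- and $PGL_2$-skein modules of $M_\Gamma$ have the same dimension. More precisely, the graded twisted skein modules of §2.1 satisfy*
$$\dim\mathrm{Sk}^b_a(M_\Gamma)=\dim\mathrm{Sk}^a_b(M_\Gamma)\qquad\text{for all }a,b\in H_1(M_\Gamma;\mathbb F_2).$$

Thus skein Langlands duality holds on the very manifolds where its DT version fails.

As in [Kin, GJV], we study modules over the skein algebra of a torus through a quantum torus. The main new step is to find the composition factors of the skein module of (planar surface)$\times S^1$ over its boundary algebra.

## 2. Preliminaries

Put $s=-t$, $q=t^2$ and $[n]=(q^n-q^{-n})/(q-q^{-1})$.

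### 2.1 Twists and gradings

Let $\beta\subset M$ be an embedded graph that is a mod 2 cycle. Define $\mathrm{Sk}(M;\beta)$ as the quotient of $\mathrm{Sk}(M\setminus\beta)$ by the rule that passing a strand across $\beta$ multiplies a link by $-1$ (compare [Jor]). It is graded by $H_1(M;\mathbb F_2)$.

If $\beta+\beta'$ bounds a mod 2 chain $F$, then $\gamma\mapsto(-1)^{\gamma\cdot F}\gamma$ is a graded isomorphism between the two twisted modules. We therefore write
$$\mathrm{Sk}(M;\beta)=\mathrm{Sk}^b(M)=\bigoplus_a\mathrm{Sk}^b_a(M),\qquad b=[\beta].$$
A class $h\in H^1(M;\mathbb F_2)$ acts on links by $\gamma\mapsto(-1)^{h(\gamma)}\gamma$.

### 2.2 Known facts

For a lattice $\Lambda$ with a unimodular skew form, let $A(\Lambda)$ be the $K$-algebra with basis $E_x$, $x\in\Lambda$, and product $E_xE_y=s^{x\cdot y}E_{x+y}$. Let $w$ be the involution $E_x\mapsto E_{-x}$, and put $W=\{1,w\}$. For an oriented torus $T$, write $A=A(H_1(T))$ and $B=A^W$. Reversing the orientation gives the opposite algebras.

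**(F1)** [FG] The skein algebra of $T$ is $B$. A simple closed curve of class $x\ne0$ corresponds to $-(E_x+E_{-x})$. Two curves meeting once generate $B$ over $K$. (To pass from the normalization of [FG] to ours, change the sign of the basis element for each $x\notin2\Lambda$.)

**(F2)** [Lic] The skein module of a solid torus has a basis $v_n$, $n\ge1$, where $v_n$ is $(-1)^{n-1}$ times the core coloured by the Jones–Wenzl idempotent on $n-1$ strands. The longitude sends $v_n$ to $-(v_{n+1}+v_{n-1})$, with $v_0=0$. The meridian multiplies $v_n$ by $-(q^n+q^{-n})$. An unknot coloured $v_n$ has value $[n]$.

**(F3)** [HP, Prz] The skein module of $\#^2(S^2\times S^1)$ is one-dimensional, spanned by the empty link. We also use the standard fusion rule. Suppose a link meets a sphere in just two points, on different components coloured $v_n$ and $v_{n'}$. Then it vanishes unless $n=n'$. If $n=n'$, it equals $1/[n]$ times the link obtained by banding these components together along an arc in the sphere.

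**(F4)** If a separating torus $T$, disjoint from $\beta$, cuts $M$ into $N_1$ and $N_2$, then
$$\mathrm{Sk}(M;\beta)=\mathrm{Sk}(N_1;\beta\cap N_1)\otimes_B\mathrm{Sk}(N_2;\beta\cap N_2).$$

Indeed, Walker's gluing formula [GJS, §2] expresses the left side as a tensor product over the skein category of $T$. Its proof takes place near $T$ and is unaffected by $\beta$. Since $T$ separates, only configurations with an even number of points contribute. By [GJV, Theorem 1.5], the empty configuration and a single point generate the category of modules over the skein category. By parity, every even configuration is then a summand of a sum of copies of the empty one. So the tensor product may be taken over $\mathrm{End}(\emptyset)=B$.

### 2.3 Modules over quantum tori

If $N$ has a compatible involution $w$, write $N^\pm$ for its eigenspaces.

**Lemma 2.1.**

(a) *$A$ is projective over $B$ on either side.*

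(b) *Every joint $W^n$-eigenspace of a simple $A^{\otimes n}\rtimes W^n$-module is a simple $B^{\otimes n}$-module.*

(c) *For a right module $N$ and a left module $N'$ over $A\rtimes W$, and signs $\alpha,\alpha'$, there is a natural isomorphism $\mathrm{Tor}^B_i(N^\alpha,N'^{\alpha'})\cong\mathrm{Tor}^A_i(N,N')^{\alpha\alpha'}$.*

*Proof.* In the quotient of $A\rtimes W$ by the ideal generated by either idempotent $(1\pm w)/2$, the element $w$ is a scalar. Hence $E_{2x}=1$ there for all $x$. These elements commute only up to nontrivial powers of $q$, so the quotient is zero. Each idempotent therefore gives a Morita equivalence between $A\rtimes W$ and $B$. This implies (a) and (b).

For (c), multiply the two involutions by $\alpha$ and $\alpha'$ and apply Morita invariance. Then use $\mathrm{Tor}^{A\rtimes W}_i=(\mathrm{Tor}^A_i)^W$. ∎

For a primitive Lagrangian sublattice $L\subset\Lambda$ and a character $\chi:L\to\{\pm1\}$, put
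$$O(L,\chi)=A(\Lambda)\Big/\sum_{x\in L}A(\Lambda)(E_x-\chi(x)).$$
This module has a basis indexed by $\Lambda/L$. The basis vectors are joint eigenvectors for $L$ with distinct characters, and $\Lambda$ permutes their lines transitively. Hence $O(L,\chi)$ is simple. It determines $L$, since $E_x$ has an eigenvector only when $x\in L$. The involution $w$ acts on it, fixing the generator.

Let $P_n$ be the sphere with $n$ holes. On the $i$th boundary torus of $P_n\times S^1$, let $x_i$ be the class of the boundary of $P_n$ and $y_i$ the class of the fibre $y$, oriented so that $x_i\cdot y_i=1$. Put $X_i=E_{x_i}$ and $Y_i=E_{y_i}$, so that $X_iY_i=qY_iX_i$.

The kernel $L_n$ of $H_1(\partial P_n\times S^1)\to H_1(P_n\times S^1)$ is spanned by $\sum x_i$ and the $y_i-y_j$. Put
$$O_n=O(L_n,1),\qquad D_\varepsilon=A/A(Y-\varepsilon)\quad(\varepsilon=\pm1).$$
Our building blocks are the $B^{\otimes n}$-modules
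$$\mathrm{Ab}_n=O_n^{(-1)^n},\qquad I_n(\eta)=\bigoplus_{\varepsilon=\pm1}D_\varepsilon^{-\eta_1}\boxtimes\dots\boxtimes D_\varepsilon^{-\eta_n}\quad(\eta\in\{\pm1\}^n).$$

A class $h\in H^1(P_n\times S^1;\mathbb F_2)$ acts on $A^{\otimes n}$ by $E_x\mapsto(-1)^{h(x)}E_x$. This induces *natural actions* on $O_n$ and $I_n(\eta)$, taking generators to generators. The two values of $\varepsilon$ are exchanged when $h(y)=1$. We give $I_n(\eta)$ the natural action, and we give $\mathrm{Ab}_n$ the natural action multiplied by $(-1)^{nh(y)}$. "Equivariant" refers to these actions. Multiplying the action on $I_n(\eta)$ by $(-1)^{h(y)}$ gives an isomorphic object.

**These equivariant modules are simple.** The two summands of $I_n(\eta)$ are simple by Lemma 2.1(b). They are distinguished by the eigenvalues of $Y_1+Y_1^{-1}$, and the group exchanges them. The module $\mathrm{Ab}_n$ is a joint eigenspace of the module induced from $O_n$ along the diagonal $W\subset W^n$. That induced module is the sum of the pairwise non-isomorphic simple modules $O(\sigma L_n,1)$, $\sigma\in W^n/W$, permuted transitively. So it is simple, and Lemma 2.1(b) applies.

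## 3. The pair of pants

Write $\mathcal P_n=\mathrm{Sk}(P_n\times S^1)$. By (F2), the map $v_k\mapsto Y^k-Y^{-k}$ gives $\mathcal P_1\cong\mathrm{Ab}_1$. By (F1), $\mathcal P_2\cong\mathrm{Ab}_2$. Both isomorphisms are equivariant.

Dąbkowski and Mroczkowski [DM] found a basis of $\mathcal P_3$. We need its module structure. Enlarge $O_3$ by allowing rational coefficients:
$$\mathcal F=\bigoplus_{\lambda\in\mathbb Z^3/\mathbb Z(1,1,1)}X^\lambda K(Y),$$
where $X_1X_2X_3\,g(Y)=g(qY)$ and $Y_iX^\lambda g=q^{-\lambda_i}X^\lambda Yg$. The submodule with Laurent polynomial coefficients is $O_3$.

**Theorem 3.1.** *There is an injective $B^{\otimes3}$-linear map $\Phi:\mathcal P_3\to\mathcal F$ with $\Phi(\emptyset)=\xi:=1/(Y-Y^{-1})$. It induces an equivariant exact sequence*
$$0\to\mathrm{Ab}_3\to\mathcal P_3\to I_3(-,-,-)\to0 .$$

*Proof.* **Step 1: construction of $\Phi$.** Fill each boundary torus with a solid torus having meridian $y_i$ and longitude $x_i$. The result is $\partial(P_3\times D^2)=\#^2(S^2\times S^1)$.

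For $\gamma\in\mathcal P_3$, let $F_\gamma(n_1,n_2,n_3)\in K$ be the value of $\gamma$ together with the three cores coloured $v_{n_i}$. We identify two functions if they agree whenever all $n_i$ are large. Let $X_i$ act on functions by the shift $n_i\mapsto n_i+1$, and let $Y_i$ act by multiplication by $q^{n_i}$. By (F1) and (F2), the map $\gamma\mapsto F_\gamma$ is $B^{\otimes3}$-linear.

Two arcs that cut $P_3$ into a disc give two spheres in the filled manifold. Applying (F3) along both turns the cores into a single zero-framed unknot. Hence $F_\emptyset$ vanishes off the diagonal, and
$$F_\emptyset(n,n,n)=[n]^{-2}[n]=1/[n].$$

The module $\mathcal F$ embeds in this space of functions. The element $X^\lambda g$ goes to the function with value $g(q^k)$ at $(k,k,k)-\lambda$ and value zero elsewhere. Under this embedding, $F_\emptyset=(q-q^{-1})\xi$.

Finally, $\emptyset$ generates $\mathcal P_3$. To see this, project a generic link to $P_3$. Over each double point, bring the two strands together vertically and apply the Kauffman relation. The resulting links project to disjoint simple closed curves. These are trivial or boundary-parallel, so they can be moved into a collar of the boundary. Therefore $\Phi(\gamma)=F_\gamma/(q-q^{-1})$ takes values in $\mathcal F$.

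**Step 2: a spanning set.** Write $[a,k]_i=E_{ax_i+ky_i}+E_{-ax_i-ky_i}$. The elements
$$z(a,k)=[a_1,k_1]_1[a_2,k_2]_2[a_3,k_3]_3\,\emptyset\qquad(a\in\mathbb Z_{\ge0}^3,\ k\in\mathbb Z^3)$$
span $\mathcal P_3$. Call $|a|=a_1+a_2+a_3$ the degree. We use two relations; the second is a form of the arrow moves of [DM, DW].

(i) $[0,k]_i\emptyset=[0,k]_j\emptyset$, because both sides are the same polynomial in the fibre.

(ii) If $i\neq j$ and $a_i,a_j\ge1$, then $z(a,k)$ is a nonzero multiple of $z(a,k+e_i+e_j)$ modulo terms of lower degree.

To prove (ii), take a figure-eight curve in $P_3$ whose lobes go around holes $i$ and $j$. It follows $x_i$ on the first lobe and $-x_j$ on the second. Lift it to a knot whose height in $S^1=\mathbb R/\mathbb Z$ changes by $k_i+\theta$ along the first lobe and by $-(k_j+\theta)$ along the second. These knots are isotopic for $0<\theta<1$.

Resolve the crossing for $\theta$ near $0$. Up to nonzero scalars, one resolution is $[1,k_i]_i[1,k_j]_j\emptyset$. The other is a single curve of degree one, parallel to the third boundary torus. For $\theta$ near $1$ we instead obtain $[1,k_i+1]_i[1,k_j+1]_j\emptyset$ and a curve of degree one.

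This proves (ii) in degree two. The general case follows by left multiplication, since $[a-1,0][1,k]$ is a nonzero multiple of $[a,k]$ modulo lower degree.

Let $j(a)$ be the first index with $a_j>0$, and put $j(0)=1$. Write $z_{a,\kappa}=z(a,\kappa e_{j(a)})$. By (i), (ii) and induction on degree, $\mathcal P_3$ is spanned by the $z_{a,\kappa}$ with

- $\kappa\ge0$, if $a=0$;
- $\kappa\in\mathbb Z$, if one or two of the $a_i$ are positive;
- $\kappa\in\{0,1\}$, if all three are positive.

The last case uses $\mathbb Z^3/\langle e_i+e_j:i\ne j\rangle\cong\mathbb Z/2$.

**Step 3: polar parts.** We have $\xi=\sum_{\varepsilon=\pm1}\frac1{2(Y-\varepsilon)}$. Let $1_\varepsilon$ be the class of the $\varepsilon$-th summand in $\mathcal F/O_3$. It is nonzero and is killed by each $Y_i-\varepsilon$. So these two classes generate a copy of $D_+^{\boxtimes3}\oplus D_-^{\boxtimes3}$. The class of $\Phi(z_{a,\kappa})$ is a nonzero multiple of
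$$\sum_\varepsilon\varepsilon^\kappa\prod_i(X_i^{a_i}+X_i^{-a_i})\,1_\varepsilon.\tag{3.1}$$

**Step 4: injectivity.** Suppose $\Phi$ kills a nontrivial linear combination of the spanning elements. The vectors (3.1) for different $a$ lie in independent subspaces, and for fixed $a$ those with $\kappa=0,1$ are independent. So no term with all $a_i>0$ occurs.

Among the terms that occur, choose $a$ of maximal degree. Obtain $\lambda$ from $a$ by negating its second nonzero entry, if there is one. Put $\|\lambda\|=\max\lambda_i-\min\lambda_i$. This is well defined modulo $(1,1,1)$, and $\|\lambda\|=|a|$.

The components of $\Phi(z_{a',\kappa})$ are indexed by the vectors $(\pm a'_1,\pm a'_2,\pm a'_3)$. Such a vector has norm at most $|a'|$, with equality only if its median entry is zero. Each class modulo $(1,1,1)$ has exactly one representative with median zero. Hence only terms with $a'=a$ contribute to the $\lambda$-component.

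Their contributions are nonzero multiples of $X^\lambda Y^\kappa\xi$ if $a\ne0$, and of $(Y^\kappa+Y^{-\kappa})\xi$ if $a=0$. These are linearly independent, a contradiction.

**Step 5: the exact sequence.** The image of $\mathcal P_3$ in $\mathcal F/O_3$ is generated by $1_++1_-$. It therefore equals $I_3(-,-,-)$, a sum of two non-isomorphic simple modules.

Since $w\xi=-\xi$, the kernel is a submodule of $O_3^-=\mathrm{Ab}_3$. It contains $(Y_1-Y_1^{-1})^2\xi\neq0$, so it equals $\mathrm{Ab}_3$ by simplicity.

The natural action of $h$ on $\mathcal F$, multiplied by $(-1)^{h(y)}$, fixes $\xi$. This gives equivariance. ∎

## 4. Spheres with more holes

**Theorem 4.1.** *The equivariant module $\mathcal P_n$ has finite length. Its composition factors are $\mathrm{Ab}_n$, once, and $I_n(\eta)$ with multiplicity $c(k)$, where $k$ is the number of minus signs in $\eta$.*

*Proof.* The cases $n\le3$ are in §3. Assume the statement for some $n\ge3$. By (F4), $\mathcal P_{n+1}=\mathcal P_n\otimes_B\mathcal P_3$.

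**The higher Tor groups of this product vanish.** It suffices to check this with $\mathcal P_n$ replaced by each composition factor. The module $O_n$ is free over any one factor $A$, so $\mathrm{Ab}_n$ is projective over $B$.

Over the same $B$, the module $I_n(\eta)$ is a direct sum of summands of the $D_\varepsilon$. The resolution
$$0\to A\xrightarrow{\,Y-\varepsilon\,}A\to D_\varepsilon\to0\tag{4.1}$$
shows that it has projective dimension at most one. So its $\mathrm{Tor}_1$ with $\mathcal P_3$ injects into its $\mathrm{Tor}_1$ with $\mathcal F$. Over one factor $A$, the module $\mathcal F$ is a direct sum of copies of the Ore localization of $A$ at the nonzero polynomials in $Y$. It is therefore flat over $A$, and hence over $B$. This proves the claim.

We may thus compute the class of $\mathcal P_{n+1}$ in the Grothendieck group by summing Euler characteristics of Tor over pairs of composition factors. Over $A$ we have three calculations.

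1. $O_n\otimes_AO_3\cong O_{n+1}$, with no higher Tor.
2. $O_n\otimes_AD_\varepsilon\cong D_\varepsilon^{\boxtimes(n-1)}$, with no higher Tor.
3. $\mathrm{Tor}^A_*(D_\varepsilon,D_{\varepsilon'})=0$ if $\varepsilon\ne\varepsilon'$. If $\varepsilon=\varepsilon'$, then $\mathrm{Tor}_0$ and $\mathrm{Tor}_1$ are lines on which $w$ acts by $+1$ and $-1$ respectively.

In 1 and 2, freeness shows that the product is nonzero and has no higher Tor. The product is generated over the remaining algebras by $1\otimes1$, which satisfies the defining relations of the simple module on the right.

For 3, the resolution (4.1) identifies Tor with the homology of the infinite cyclic group generated by $\varepsilon Y$, acting on $D_{\varepsilon'}$. The eigenvalues are $\varepsilon\varepsilon'q^j$, $j\in\mathbb Z$. Only the generator of $D_{\varepsilon'}$ can contribute, and only when $\varepsilon=\varepsilon'$. The involution fixes this generator and inverts the group, which gives the signs.

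The isomorphisms in 1 and 2 respect the natural actions of $h$. In 3, a class with $h(y)=0$ acts trivially on the lines, and a class with $h(y)=1$ exchanges the two values of $\varepsilon$. So Lemma 2.1(c) gives the following equivariant rules.

- Gluing $\mathrm{Ab}_n$ to $\mathrm{Ab}_3$ gives $\mathrm{Ab}_{n+1}$.
- Gluing $\mathrm{Ab}_n$ to a factor of $I(\eta)$ with sign $\eta_0$ replaces that sign by $n-1$ signs, summed over all choices with product $\eta_0$.
- Gluing two modules $I$ along factors with signs $\eta_0,\eta_0'$ deletes these factors and multiplies the class by $\eta_0\eta_0'$.

Now consider $I_{n+1}(\eta_1,\dots,\eta_{n-1},\eta',\eta'')$, with $k$ minus signs among the first $n-1$ entries. The contributions to its multiplicity are:

| $(\eta',\eta'')$ | $\mathrm{Ab}_n\otimes I_3$ | $I_n\otimes\mathrm{Ab}_3$ | $I_n\otimes I_3$ |
|---|---|---|---|
| $(+,+)$ | $0$ | $c(k)$ | $0$ |
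| $(+,-)$ or $(-,+)$ | $0$ | $c(k+1)$ | $0$ |
| $(-,-)$ | $1$ if $k$ is odd, else $0$ | $c(k)$ | $c(k+1)-c(k)$ |

The row sums are $c(k)$, $c(k+1)$ and $c(k+2)$, as required. ∎

## 5. The dimension formula

The manifold $M_\Gamma$ is a union of pieces $P_{\deg v}\times S^1$, glued along one separating torus for each edge. Write $y_v$ for the fibre of piece $v$. On the torus of an edge $vj$, the classes $y_v,y_j$ form a basis. In piece $v$ one has the homology relation $\sum_jQ_{vj}y_j=0$. Thus
$$H_1(M_\Gamma)=\operatorname{coker}Q,\qquad H^1(M_\Gamma;\mathbb F_2)=\{h\in\mathbb F_2^V:Qh=0\}.$$

For $b\in\mathbb F_2^V$, twist along one fibre in each piece with $b_v=1$. Let $\tau(h,b)$ be the trace of $h$ on $\mathrm{Sk}^b(M_\Gamma)$.

Given a state and a component $C$, set $z_v=\varepsilon_v$ for $v\in S$ and define
$$Z_C(\varepsilon,b)=\Big\{(z_i)_{i\in C},\ z_i\in\mathbb C^*:\ \prod_jz_j^{Q_{ij}}=(-1)^{b_i}\text{ for }i\in C\Big\}.$$
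This is a fibre of an isogeny of tori, so it consists of $d_C$ reduced points. Let $f_C(\varepsilon;h,b)$ count those with $z_i^2=(-1)^{h_i}$ for all $i\in C$. Put $\delta_C(h)=1$ if $h$ vanishes on the vertices of $C$, and $\delta_C(h)=0$ otherwise.

**Theorem 5.1.** *If $\Gamma$ is nondegenerate, then*
$$\tau(h,b)=\sum_{\substack{(S,\varepsilon,\eta)\\ h|_S=0}}c(\eta)\prod_C\frac{d_C\,\delta_C(h)+\eta_Cf_C(\varepsilon;h,b)}2 .$$

Theorem B is the case $h=b=0$.

*Proof.* By (F4), $\mathrm{Sk}^b(M_\Gamma)$ is the tensor product of the modules of the pieces over one copy of $B$ for each edge.

If $b_v=1$, join the twisting fibre to the first boundary torus of its piece by a vertical annulus $F$. The map $\gamma\mapsto(-1)^{\gamma\cdot F}\gamma$ identifies the twisted module with $\mathcal P_n$ pulled back along $X_1\mapsto-X_1$. This leaves each $I_n(\eta)$ unchanged up to equivariant isomorphism. In $O_n$, it changes the relation $\prod X_i=1$ to $\prod X_i=-1$.

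Choose a composition factor at each vertex. By Theorem 4.1, this amounts to choosing the set $S$ of vertices with a factor $I$, together with signs $\eta$. Each choice occurs $c(\eta)$ times. We will show that its derived tensor product is finite-dimensional and concentrated in degree zero. The long exact sequences then show that $\tau(h,b)$ is the sum of the traces on these products.

The product for a given choice is a direct sum over $\varepsilon\in\{\pm1\}^S$. If $h|_S\neq0$, then $h$ fixes no summand and has trace zero. Each summand is a tensor product over the components $C$, because the factors at $S$ are external products.

Fix $C$. Its factor is assembled from eigenspaces of the possibly twisted modules $O_{\deg v}$, for $v\in C$, and of a module $D_{\varepsilon_v}$ at each end. Take $W$-equivariant projective resolutions and apply Lemma 2.1 one edge at a time. Since $\Gamma$ is a tree, each step joins two separate modules and multiplies their signs.

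The result is one eigenspace of $w$ on the corresponding derived tensor product over the algebras $A$. Its sign is
$$\prod_{v\in C}(-1)^{\deg v}\prod_{\text{ends}}(-\eta)=\eta_C,$$
because $\sum_{v\in C}\deg v$ plus the number of ends is twice the number of edges of $C$.

To compute the product over the algebras $A$, let $\Lambda$ be the sum, over the edges of $C$, of two copies of $H_1(T)$ with opposite forms. The external product of our modules is a single module $O(L,\chi)$ over $A(\Lambda)$. Let $\Delta\subset\Lambda$ be the antidiagonal Lagrangian. Tensoring over the edges means taking $\Delta$-coinvariants. Since $A(\Lambda)$ is free over $K[\Delta]$, the derived product is the group homology $H_*(\Delta,O(L,\chi))$.

The group $\Lambda/(L+\Delta)$ is generated by the fibres. Its relations are $y_v=0$ at the ends and $\sum_jQ_{ij}y_j=0$ for $i\in C$. So it is $\operatorname{coker}Q_C$, which is finite by nondegeneracy. Comparing ranks gives $L\cap\Delta=0$.

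It follows that $\Delta$ permutes the basis lines of $O(L,\chi)$ freely. The higher homology vanishes, and $H_0$ has dimension $d_C$.

This last calculation also works over $\mathbb C[s^{\pm1}]$, where $H_0$ is free of rank $d_C$. Suppose $h|_S=0$. The traces of the natural involutions $h$ and $hw$ are integers, so they can be computed at $s=1$. There $H_0$ is the ring of functions on $Z_C(\varepsilon,b)$. The involution $w$ inverts all coordinates, and $h$ multiplies $z_i$ by $(-1)^{h_i}$. Counting fixed points gives
$$\operatorname{tr}h=d_C\,\delta_C(h),\qquad\operatorname{tr}hw=f_C(\varepsilon;h,b).$$
The trace on the $\eta_C$-eigenspace is $\frac12(\operatorname{tr}h+\eta_C\operatorname{tr}hw)$.

Finally, the actions on the factors $\mathrm{Ab}$ differ from the natural ones by the total sign $(-1)^{\sum h_v\deg v}$. This sign is $+1$, since
$$\sum_vh_v\deg v\equiv\sum_v(Qh)_v+h^TQh\equiv0\pmod 2 .\qquad∎$$

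## 6. Langlands duality for skein modules

### 6.1 Exchanging twist and grading

For $h,h'\in H^1(M_\Gamma;\mathbb F_2)$, put
$$\hat\tau(h,h')=2^{-|V|}\sum_{b\in\mathbb F_2^V}(-1)^{h'\cdot b}\,\tau(h,b).$$
Up to a constant, this is the Fourier transform of $\dim\mathrm{Sk}^b_a(M_\Gamma)$ in both variables. To prove the refined statement of Theorem C, it suffices to show that $\hat\tau$ is symmetric.

In Theorem 5.1, the term of a state does not depend on $b|_S$. So it survives only if $h'|_S=0$ as well as $h|_S=0$. The remaining average factors over the components. Lift $h,h'$ to vectors with entries in $\{0,1\}$, and write $h_C,h'_C$ for their restrictions to $C$.

The term $d_C\delta_C(h)$ averages to $d_C\delta_C(h)\delta_C(h')$.

For the other term, let $|C|$ be the number of vertices of $C$. There are $2^{|C|}$ vectors $z$ with $z_i^2=(-1)^{h_i}$ for all $i\in C$. Since $Qh$ is even, each lies in $Z_C(\varepsilon,b)$ for exactly one $b|_C$. For that choice,
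$$(-1)^{h'_C\cdot b}=\prod_{i\in C}\prod_jz_j^{Q_{ij}h'_i}=(-1)^{h_C^TQ_Ch'_C/2}\,\sigma_C,\qquad \sigma_C:=\prod_{v\in S}\varepsilon_v^{\sum_{i\in C}Q_{vi}h'_i}.$$
Here we used that every entry of $Q_Ch'_C$ is even. The right side is independent of $z$, so it is the required average.

If $\delta_C(h')=1$, then $\sigma_C=1$. We may therefore factor $\sigma_C$ out of both terms. Moreover $\prod_C\sigma_C=\prod_{v\in S}\varepsilon_v^{(Qh')_v}=1$. Hence
$$\hat\tau(h,h')=\sum_{\substack{(S,\varepsilon,\eta)\\h|_S=h'|_S=0}}c(\eta)\prod_C\frac{d_C\,\delta_C(h)\delta_C(h')+\eta_C(-1)^{h_C^TQ_Ch'_C/2}}2 .$$
This is symmetric in $h$ and $h'$. Thus $\dim\mathrm{Sk}^b_a=\dim\mathrm{Sk}^a_b$.

### 6.2 The $PGL_2$-skein module

The module $\mathrm{Sk}_{PGL_2}(M)$ is the skein module of the ribbon subcategory of even colours. The following description belongs to the 1-form symmetry picture of Gunningham, Jordan and Safronov presented in [Jor]. We include a proof.

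**Lemma 6.1.** *For closed connected $M$, $\ \mathrm{Sk}_{PGL_2}(M)\cong\bigoplus_{b\in H_1(M;\mathbb F_2)}\mathrm{Sk}^b_0(M)$.*

*Proof.* All homology is taken mod 2. Choose a wedge of circles $\Theta\subset M$ whose complement $N$ is an open handlebody. Let $U$ be the quotient of $\mathrm{Sk}(N)$ in which two parallel strands may pass together across an edge of $\Theta$. It is graded by $H_1(N)$.

The bases of coloured spines identify $\mathrm{Sk}_{PGL_2}(N)$ with the degree-zero part of $\mathrm{Sk}(N)$. The same holds for relative skein modules with evenly coloured endpoints. By general position, $\mathrm{Sk}_{PGL_2}(M)$ is obtained by allowing evenly coloured strands to cross $\Theta$. After expanding the idempotents, such a crossing can be made two strands at a time. Hence $\mathrm{Sk}_{PGL_2}(M)=U_0$.

For an edge $e$ of $\Theta$, let $J_e$ be the operator on $U$ that inserts a small meridian of $e$ and divides by $-t^2-t^{-2}$. Pass any strand across $e$ together with an adjacent arc of this meridian. The meridian becomes a trivial circle, so $J_e$ has the same effect as passing one strand across $e$. In particular $J_e^2=1$.

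The $J_e$ therefore define an action of $H_2(M,N)=\mathbb F_2^{\text{edges}}$ on $U$. For a union $\beta$ of circles of $\Theta$, the joint eigenspace on which $J_e=-1$ exactly for $e\subset\beta$ is $\mathrm{Sk}(M;\beta)$.

This action shifts degrees by the map $\partial$ in the exact sequence
$$0\to H_2(M)\to H_2(M,N)\xrightarrow{\partial}H_1(N)\to H_1(M)\to0 .$$
So the part of $U$ with degrees in $\operatorname{im}\partial$ is induced from the $H_2(M)$-module $U_0$. By Frobenius reciprocity, $\mathrm{Sk}^{[\beta]}_0(M)$ is the eigenspace of $U_0$ for the character of $H_2(M)$ given by intersection with $\beta$. Poincaré duality finishes the proof. ∎

Consequently
$$\dim\mathrm{Sk}_{PGL_2}(M_\Gamma)=\sum_b\dim\mathrm{Sk}^b_0=\sum_b\dim\mathrm{Sk}^0_b=\dim\mathrm{Sk}(M_\Gamma).$$
This completes the proof of Theorem C.

## 7. The counterexamples

We need two local properties of $\varphi$. Both follow from its construction as a sheaf of vanishing cycles, and both hold for any orientation data [BBDJS, BBBJ].

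- On a smooth scheme or stack of dimension $d$, the sheaf $\varphi$ is a rank-one local system placed in degree $-d$.
- At an isolated point with trivial stabilizer, $\varphi$ is a vector space in degree zero. Its dimension is a Milnor number, so it is nonzero.

We also use the standard presentation of $\pi_1M_\Gamma$ [Mum]. It has one generator $g_v$ for each fibre. Adjacent generators commute, and $g_v^{Q_{vv}}\prod_{j\sim v}g_j=1$, with a chosen order of the neighbours.

At a trivalent node in $S$, only $\eta=(-,-,-)$ contributes to Theorem B, with weight 1.

### 7.1 The group of $M_m$

Let $p$ and $r$ be the fibres at the leaves of the two legs at $u$, with $r$ on the chain. Let $x,x'$ be the fibres at the leaves attached to $v$. Put $g=g_u$ and $\mu=g_v$. The relations reduce to
$$p^2=r^{2m+1}=g,\qquad\mu=r^{-m}p,\qquad x^2=x'^2=\mu,\qquad xx'=\mu^2g^{-1}.$$
Eliminate $x'$ using $k=xx'^{-1}=\mu g^{-1}$. Then
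$$\pi_1M_m=\langle p,r,x\mid p^2=r^{2m+1},\ x^2=\mu,\ xkx^{-1}=k^{-1}\rangle,$$
where $\mu=r^{-m}p$ and $k=\mu p^{-2}$.

In any quotient in which $p$ and $r$ commute, we have $r=\mu^2$ and $p=\mu^{2m+1}$. Such a quotient is generated by $x$. In particular $H_1(M_m)=\mathbb Z/(16m+4)$.

### 7.2 Proof of Theorem A(1)

The legs at $u$ have determinants $2$ and $2m+1$ in absolute value. The component of $\Gamma_m\setminus\{v\}$ containing $u$ has $d=1$. The component of $\Gamma_m\setminus\{u\}$ containing $v$ has $d=4$. So $\Gamma_m$ is nondegenerate.

A leaf of weight $-2$ next to a node in $S$ contributes a factor $0$ if $\varepsilon=1$, and a factor $1$ if $\varepsilon=-1$. So we may take $\varepsilon=-1$ throughout. The contributions to Theorem B are as follows.

- $S=\emptyset$ contributes $(16m+4+2)/2=8m+3$.
- $S=\{v\}$ contributes $0$, because the component containing $u$ gives $(1-1)/2$.
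- For $S=\{u\}$, the chain gives $m$. On the component containing $v$, the equations are $z_1^2=z_2^2=z_v$ and $z_1z_2=-z_v^2$. They have two solutions in signs, giving the factor $(4-2)/2=1$. The contribution is $m$.
- For $S=\{u,v\}$, the chain gives $m$ and the open edge gives $(1+1)/2=1$. The contribution is $m$.

Hence $\dim\mathrm{Sk}(M_m)=10m+3$.

Next we show that every $\rho:\pi_1M_m\to SL_2(\mathbb C)$ has cyclic image. Otherwise $\rho(p)$ and $\rho(r)$ do not commute. A noncentral element of $SL_2(\mathbb C)$ has abelian centralizer, so $\rho(g)=\pm1$. Then $\rho(k)=\pm\rho(x)^2$ commutes with $\rho(x)$. The last relation gives $\rho(k)^2=1$, so $\rho(k)=\pm1$. Thus $\rho(\mu)=\pm1$ and $\rho(p)=\pm\rho(r)^m$, a contradiction.

So $R(M_m)$ consists of two central points and $8m+1$ orbits $SL_2/\mathbb C^*$.

For $\rho=\chi\oplus\chi^{-1}$, the adjoint representation is $\mathbb C\oplus\chi^2\oplus\chi^{-2}$. We have $H^1(M_m;\mathbb C)=0$. If $\chi^2\ne1$, a nonzero class in $H^1(M_m;\chi^{\pm2})$ would give a nonabelian triangular representation, which we have excluded. Hence $H^1(M_m;\operatorname{ad}\rho)=0$. The scheme $R(M_m)$ is therefore smooth, and its components are these orbits.

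Each central point contributes one dimension to $H^0(R(M_m),\varphi)$. Each other orbit has complex dimension 2 and is homotopy equivalent to $S^2$, so it contributes $H^2(S^2)=\mathbb C$. The total is $8m+3$. ∎

### 7.3 Proof of Theorem A(2)

By §7.2, $\mathrm{Loc}_{SL_2}(M_m)$ is a disjoint union of copies of $BSL_2$ and $B\mathbb C^*$. These are smooth, simply connected stacks of dimensions $-3$ and $-1$, and their cohomology lies in even degrees. So $H^*(\mathrm{Loc}_{SL_2}(M_m),\varphi)$ lies in odd degrees.

Now let $\rho:\pi_1M_m\to PGL_2(\mathbb C)$ have noncyclic image. The noncommuting elements $\rho(p),\rho(r)$ have lifts to $SL_2$ satisfying $p^2=r^{2m+1}$, since we may change the sign of the second lift. As before, this forces $\rho(g)=1$.

Then $\rho(p)$ and $\rho(\mu)=\rho(k)=\rho(x)^2$ are involutions. Together they generate the same group as $\rho(p)$ and $\rho(r)$, which is thus dihedral of order dividing $4m+2$. The element $\rho(x)$ is one of the two square roots of $\rho(\mu)$. So there are finitely many conjugacy classes of such $\rho$. Each is irreducible, so its orbit is closed.

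The representations with cyclic image also form finitely many closed orbits. Hence every point of $\mathrm{Loc}_{PGL_2}(M_m)$ is isolated.

One such point is given by rotations in $SO(3)$. Let $\rho(r)$ be the rotation through $2\pi/(2m+1)$ about the vertical axis, and let $\rho(p)$ be a half-turn about a horizontal axis. Then $\rho(\mu)$ is a half-turn about a horizontal axis. Let $\rho(x)$ be a quarter-turn about that axis. All three relations hold.

The elements $\rho(r)$ and $\rho(x)$ have order greater than two and different axes. Their centralizers are distinct maximal tori of $PGL_2(\mathbb C)$, which meet trivially. This isolated point therefore has trivial stabilizer, and $H^0(\mathrm{Loc}_{PGL_2}(M_m),\varphi)\ne0$. ∎

### 7.4 Proof of Theorem A(3)

The tree $\Gamma'$ is unimodular, and so is the large component left after deleting one node. The middle chain $(-6,-6)$ has determinant $35$. So $\Gamma'$ is nondegenerate, and Theorem B gives
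$$\dim\mathrm{Sk}(M')=1+0+0+\frac{35+1}2=19 .$$

The group $\pi_1M'$ is an amalgam of two trefoil groups $G_i=\langle p_i,r_i\mid p_i^2=r_i^3\rangle$. Put $g_i=p_i^2$ and $\mu_i=r_i^{-1}p_i$. The amalgamation is along $\pi_1T=\langle\mu_1,\mu_2\rangle\cong\mathbb Z^2$, with
$$g_1=\mu_1^6\mu_2^{-1},\qquad g_2=\mu_1^{-1}\mu_2^6 .$$

Let $\rho\in R(M')$. If $\rho(G_1)$ is abelian, then $\rho(g_1)=\rho(\mu_1)^6$, so $\rho(\mu_2)=1$. Since $\mu_i$ normally generates $G_i$, it follows that $\rho$ is trivial. The same holds with the indices exchanged. The trivial representation is an isolated reduced point, because $H^1(M';\mathbb C)=0$.

Otherwise both restrictions are nonabelian. Then $\rho(g_i)=-1$, $\operatorname{tr}\rho(p_i)=0$ and $\operatorname{tr}\rho(r_i)=1$. The elements $g_1,g_2$ generate a subgroup of index 35 in $\pi_1T$. So $\rho|_T$ has finite image and equals $\chi\oplus\chi^{-1}$, for one of the 35 characters with $\chi(g_1)=\chi(g_2)=-1$.

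One of these characters takes values in $\pm1$, and it is excluded because $\rho(\mu_i)$ is not central. This leaves 17 pairs $\{\chi,\chi^{-1}\}$.

A representation of $G_i$ with these traces of $p_i$ and $r_i$ is reducible only if $\operatorname{tr}\rho(\mu_i)=\pm\sqrt3$. This cannot happen, since $\chi(\mu_i)^{70}=1$. So each pair determines an irreducible representation of each $G_i$, uniquely up to conjugacy. The gluings are parametrized by the centralizer of $\rho(\pi_1T)$ modulo $\pm1$. We obtain 17 components, each parametrized bijectively by $PGL_2\times\mathbb C^*$.

These components are smooth. In a first-order deformation of an irreducible representation of $G_i$, the central element $g_i$ stays equal to $-1$. So $H^1(G_i;\operatorname{ad}\rho)$ is the line given by varying $\operatorname{tr}\mu_i$. It maps isomorphically onto the annihilator of $g_i$ in
$$H^1(T;\operatorname{ad}\rho)=\mathrm{Hom}(\pi_1T,\mathbb C).$$
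The two annihilators are distinct. Mayer–Vietoris then gives $H^1(M';\operatorname{ad}\rho)\cong H^0(T;\operatorname{ad}\rho)=\mathbb C$, so the tangent space to $R(M')$ has dimension 4.

Each of the 17 components is thus homotopy equivalent to the closed connected 4-manifold $SO(3)\times S^1$. Its contribution to $H^0(R(M'),\varphi)$ is its fourth cohomology with rank-one coefficients, which has dimension at most one. The total is at most $1+17=18$. ∎

## 8. Remarks

The extra terms for $M_m$ have a geometric interpretation, which is not used in the proofs. They match pairs of representations of the two sides of the torus whose restrictions to the torus have the same character but are not conjugate. For example, $\mu$ is parabolic on one side and central on the other. Such pairs define no point of $R(M_m)$. They resemble the "flat connections at infinity" that Gukov and Putrov found in complex Chern–Simons theory [GP].

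Our examples concern the skein module over $\mathbb C(t)$, as in the statement of Conjecture 1. They do not rule out a version for the $\hbar$-adically completed skein module. They are also all toroidal. We do not know whether Conjecture 1 fails for a hyperbolic manifold, or whether Conjecture 3 holds for $SL_2$ and all closed $M$.

## References

- [AM] M. Abouzaid, C. Manolescu, *A sheaf-theoretic model for SL(2,C) Floer homology*, J. Eur. Math. Soc. 22 (2020).
- [BBBJ] O. Ben-Bassat, C. Brav, V. Bussi, D. Joyce, *A 'Darboux theorem' for shifted symplectic structures on derived Artin stacks, with applications*, Geom. Topol. 19 (2015).
- [BBDJS] C. Brav, V. Bussi, D. Dupont, D. Joyce, B. Szendrői, *Symmetries and stabilization for sheaves of vanishing cycles*, J. Singul. 11 (2015).
- [BD] G. Belletti, R. Detcherry, *An effective proof of finiteness for Kauffman bracket skein modules*, arXiv:2507.02589.
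- [Bel] G. Belletti, *Dimension bounds on skein modules*, arXiv:2611.40393.
- [DKS1] R. Detcherry, E. Kalfagianni, A. Sikora, *Kauffman bracket skein modules of small 3-manifolds*, Adv. Math. 467 (2025).
- [DKS2] R. Detcherry, E. Kalfagianni, A. Sikora, *Skein modules and character varieties of Seifert manifolds*, arXiv:2405.18557.
- [DM] M. Dąbkowski, M. Mroczkowski, *KBSM of the product of a disk with two holes and $S^1$*, Topology Appl. 156 (2009).
- [DW] R. Detcherry, M. Wolff, *A basis for the Kauffman skein module of the product of a surface and a circle*, Algebr. Geom. Topol. 21 (2021).
- [FG] C. Frohman, R. Gelca, *Skein modules and the noncommutative torus*, Trans. Amer. Math. Soc. 352 (2000).
- [GJS] S. Gunningham, D. Jordan, P. Safronov, *The finiteness conjecture for skein modules*, Invent. Math. 232 (2023).
- [GJV] S. Gunningham, D. Jordan, M. Vazirani, *Skeins on tori*, arXiv:2409.05613.
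- [GM] P. Gilmer, G. Masbaum, *On the skein module of the product of a surface and a circle*, Proc. Amer. Math. Soc. 147 (2019).
- [GP] S. Gukov, P. Putrov, *On categorification of Stokes coefficients in Chern–Simons theory*, arXiv:2403.12128.
- [GS] S. Gunningham, P. Safronov, *Deformation quantization and perverse sheaves*, arXiv:2312.07595.
- [HP] J. Hoste, J. Przytycki, *The Kauffman bracket skein module of $S^1\times S^2$*, Math. Z. 220 (1995).
- [Jor] D. Jordan, *Langlands duality for skein modules of 3-manifolds*, arXiv:2302.14734.
- [JR] D. Jordan, I. Romaidis, *Finiteness and holonomicity of skein modules*, arXiv:2509.22313.
- [Kau] Š. Kaubrys, *Cohomological Donaldson–Thomas theory for local systems on the 3-torus*, arXiv:2409.16013.
- [Kin] P. Kinnear, *Skein module dimensions of mapping tori of the 2-torus*, arXiv:2304.07332.
- [Lic] W. B. R. Lickorish, *An Introduction to Knot Theory*, Springer, 1997, Chapters 13–14.
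- [Mum] D. Mumford, *The topology of normal singularities of an algebraic surface and a criterion for simplicity*, Publ. Math. IHÉS 9 (1961).
- [Prz] J. Przytycki, *Kauffman bracket skein module of a connected sum of 3-manifolds*, Manuscripta Math. 101 (2000).
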